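# Every Banach space contains a quasi-greedy basic sequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every infinite-dimensional Banach space contains, for each $\varepsilon>0$, a $(1+\varepsilon)$-quasi-greedy basic sequence. We also prove that every semi-normalized weakly null sequence has a $(2+\varepsilon)$-quasi-greedy subsequence, and that $2$ is optimal. Finally, Elton's near-unconditionality constants satisfy $\sup_{\delta>0}K(\delta)=2$. This solves problems of Dilworth, Odell, Schlumprecht and Zsák. The main tool is a matching theorem for coloured families of finite sets, derived from the well-quasi-ordering of labelled trees.

## 1. Introduction

Scalars may be real or complex. For a sequence $(x_n)$ in a Banach space $X$, $a\in c_{00}$ and $E\subset\mathbb N$, write
$$x(a)=\sum_i a_ix_i,\qquad x_E(a)=\sum_{i\in E}a_ix_i .$$
A finite set $A$ is *greedy* for $a$ if $|a_j|\le|a_i|$ whenever $i\in A$ and $j\notin A$. A semi-normalized basic sequence is *$C$-quasi-greedy* if $\|x_A(a)\|\le C\|x(a)\|$ for all $a\in c_{00}$ and all greedy sets $A$ for $a$. The notion is due to Konyagin and Temlyakov [KT]. It is equivalent to convergence of the thresholding greedy algorithm for every vector in the closed span [W].

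Quasi-greedy sequences retain some unconditionality, and this can be a real obstruction. For example, it is how Albiac, Ansorena, Ciaurri and Varona [AACV] show that Jacobi polynomials are not quasi-greedy in $L_p$ for $p\ne2$. Full unconditionality can fail in every subsequence of a weakly null sequence [MR], and even in every basic sequence of a Banach space [GM]. The basic existence question of the theory is whether quasi-greediness can fail in the same way.

**Problem 1** ([DOSZ, Problem 5]; see also [DKK] and [AAT, §6]). Does every normalized weakly null sequence have a quasi-greedy subsequence? Does every infinite-dimensional Banach space contain a quasi-greedy basic sequence?

Elton [E] proved that for each $\delta\in(0,1]$ there is $K$ such that every normalized weakly null sequence has a subsequence, with basis constant at most $K$, satisfying
$$\|x_E(a)\|\le K\|x(a)\|\quad\text{whenever }\|a\|_\infty\le1\text{ and }E\subset\{i:|a_i|\ge\delta\}.$$
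Let $K(\delta)$ be the infimum of these $K$.

**Problem 2** ([DOSZ, Problem 2], [DLT, Problem 2]). Is $\sup_{\delta>0}K(\delta)<\infty$?

### Previously known results

Dilworth, Kalton and Kutzarova [DKK, Theorem 5.4] found $(3+\varepsilon)$-quasi-greedy subsequences in weakly null sequences having a spreading model not equivalent to the unit vector basis of $c_0$. Causey and Dilworth [CD] improved this constant to $1+\varepsilon$. The case of $c_0$ spreading models remained open.

For Problem 2, the known bounds were $K(\delta)=O(\log(1/\delta))$ as $\delta\to0$ [DKK], and $\sup_\delta K(\delta)\ge5/4$ [DOSZ]. A logarithmic bound was also known for the convex unconditionality of Argyros, Mercourakis and Tsarpalias ([AMT], [DOSZ, Theorem 4]). In addition, [DOSZ] asks whether there is an absolute constant $C$ such that every sequence equivalent to the unit vector basis of $c_0$ has a $C$-unconditional subsequence.

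### New results

We answer all these questions affirmatively.

**Theorem A.** *For every $\varepsilon>0$, every infinite-dimensional Banach space contains a normalized $(1+\varepsilon)$-quasi-greedy basic sequence.*

One cannot take $\varepsilon=0$. Indeed, $1$-quasi-greedy bases are unconditional [AA], so the space of [GM] contains none.

**Theorem B.** *For every $\varepsilon>0$, every semi-normalized weakly null sequence has a $(2+\varepsilon)$-quasi-greedy basic subsequence.*

**Theorem C.** *Let $\delta\in(0,1]$ and $\varepsilon>0$. Every normalized weakly null sequence has a subsequence $(x_n)$, with basis constant at most $1+\varepsilon$, such that*
$$\|x_E(a)\|\le(2+\varepsilon)\|x(a)\|$$
*in each of the following cases:*

1. *$\|a\|_\infty\le1$ and $|a_i|\ge\delta$ for all $i\in E$;*
2. *$\delta\sum_{i\in E}|a_i|\le\|x_E(a)\|$;*
3. *$a$ and $E$ are arbitrary, and the sequence is equivalent to the unit vector basis of $c_0$.*

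**Theorem D.** *The constant $2$ is optimal in Theorem B and in parts 1 and 3 of Theorem C. In particular, $\sup_{\delta>0}K(\delta)=2$.*

### Method

As in [DOSZ], we suppose that every subsequence carries a counterexample, and we test a functional belonging to one counterexample on the vector belonging to another. Discretizing the coefficients colours the two supports, and we must make the supports overlap only where their colours agree. The Matching Lemma of [DOSZ] handles colour classes that are successive.

Theorem 3.1 below allows arbitrary interlacing of the colours, at the cost of a bounded number of unmatched coordinates. This number may be huge, but projections onto sets of any fixed size have norm almost $1$ along a subsequence.

Sections 2 and 3 contain the combinatorics. Sections 4 and 5 prove Theorems A–C, and Section 6 proves Theorem D. For standard Banach space facts we refer to [AK].

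## 2. A doubling theorem for labelled forests

### 2.1. Forests

Let $\Sigma$ be a finite alphabet. A *forest over $\Sigma$* is a countable partially ordered set $(P,\prec)$, with nodes labelled by $\Sigma$, in which the predecessors of each node form a finite chain and there is no infinite chain. A *tree* is a forest with a least node, its root. Every forest is a disjoint union of trees.

A *morphism* is a label-preserving map $h$ such that $u\prec v$ implies $h(u)\prec h(v)$. It need not be injective. Write $P\le Q$ if there is a morphism from $P$ to $Q$.

Let $aP$ be the tree obtained by placing a new root labelled $a$ below $P$. The following facts are immediate.

* **(F1)** $\bigsqcup_iP_i\le Q$ if and only if $P_i\le Q$ for all $i$.
* **(F2)** For a tree $S$, we have $S\le\bigsqcup_iQ_i$ if and only if $S\le Q_i$ for some $i$.
* **(F3)** $aP\le aQ$ if and only if $P\le Q$. If $a\neq b$, then $aP\le bQ$ if and only if $aP\le Q$.

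The next lemma is a special case of the tree theorem of Nash-Williams and Laver [NW, L].

**Lemma 2.1.** *Forests over $\Sigma$ are well-quasi-ordered: for every sequence $(P_n)$ there are $m<n$ with $P_m\le P_n$.*

*Proof.* For completeness we derive this from the minimal bad array lemma [S], in the form stated in [FPS, §1].

An *array* in a quasi-order is a locally constant map $\phi$ on the infinite subsets $Z$ of some infinite subset of $\mathbb N$. It is *bad* if $\phi(Z)\not\le\phi(Z^-)$ for all $Z$, where $Z^-=Z\setminus\{\min Z\}$. Let $\le'$ be a well-founded partial order contained in $\le$. The lemma says that if a bad array exists, then there is a bad array $\phi$ such that no bad array $\psi$, with domain contained in that of $\phi$, satisfies $\psi(Z)<'\phi(Z)$ everywhere.

Suppose $(P_n)$ is a counterexample, and fix $a\in\Sigma$. For a node $u$ of $\bigsqcup_naP_n$, let $T_u$ be the tree of nodes $\succeq u$. Put $u\le v$ if $T_u\le T_v$, and $u\le'v$ if $u\in T_v$. Sending $Z$ to the root of $aP_{\min Z}$ gives a bad array.

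Take a minimal bad array $\phi$. By the clopen Ramsey theorem we may restrict it so that all its values have the same label $b$. Write $T_{\phi(Z)}=bQ_Z$. By (F3) and (F1), some immediate successor $\psi(Z)$ of $\phi(Z)$ satisfies $T_{\psi(Z)}\not\le Q_{Z^-}$. Choose it as a function of the pair $(\phi(Z),\phi(Z^-))$, so that $\psi$ is locally constant. Since $T_{\psi(Z^-)}\le Q_{Z^-}$, the array $\psi$ is bad. This contradicts minimality. ∎

We use two standard consequences of well-quasi-ordering. Every sequence has a $\le$-increasing subsequence. Every class has a *finite basis*, that is, a finite subclass such that each member of the class is $\ge$ some member of the subclass.

### 2.2. Patterns and markings

A family of forests is *directed* if any two members have a common $\le$-upper bound in the family. The *patterns* over $\Sigma$ form the smallest class of forests, up to isomorphism, that contains the empty forest and is closed under

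* the operations $P\mapsto aP$, and
* disjoint unions of nonempty countable directed families.

We may therefore argue by induction on the construction of a pattern.

A *substitution* assigns to each letter a nonempty finite word, possibly in another finite alphabet. It acts on forests by replacing every node with the corresponding labelled chain. Substitutions preserve $\le$ and commute with disjoint unions, so they take patterns to patterns.

For $A\subset Q$, let $Q[A]$ be obtained by *doubling* each node of $A$, that is, replacing it by a chain of two nodes with the same label.

A *marked forest* $(Q;A_1,\dots,A_r)$ is a forest with pairwise disjoint, possibly empty, antichains $A_j$. We regard it as a forest over $\Sigma\times\{0,\dots,r\}$, where $0$ means unmarked. It is a *marked pattern* if it is a pattern over this larger alphabet. Forgetting marks, renumbering marks, and doubling all nodes with a given mark (including the mark $0$) are substitutions.

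**Lemma 2.2.** *Let $(Q;A,B)$ be a marked pattern and $(S;C)$ a marked forest. If $(S;C)\le(Q;A)$ and $(S;C)\le(Q;B)$, then $S[C]\le Q$.*

*Proof.* We use induction on $(Q;A,B)$, for all $(S;C)$ at once. By (F1) we may assume that $S=aS'$ is a tree, with root $p$. We may also assume $C\ne\emptyset$, since otherwise there is nothing to prove. In particular, $Q$ is nonempty.

Suppose $(Q;A,B)$ is the union of a directed family. By (F2) and directedness, both hypotheses hold for a single member of the family. Apply the induction hypothesis to that member.

Now suppose $Q=bQ'$, with root $q$, where the induction hypothesis holds for $Q'$ with its inherited marks.

If $q\in A$, then $A=\{q\}$, because $A$ is an antichain. The first morphism forces $C=\{p\}$ and $a=b$. The second morphism sends $p$ into $B$, hence not to $q$, so $S\le Q'$. Therefore
$$S[C]=aS\le aQ'=Q.$$
The case $q\in B$ is symmetric.

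Let $q\notin A\cup B$. If $p\in C$ or $a\ne b$, neither morphism sends $p$ to $q$. Both then take values in $Q'$, and induction gives $S[C]\le Q'\le Q$. Otherwise $p\notin C$ and $a=b$. Both morphisms send $S'$ into $Q'$, so induction gives $S'[C]\le Q'$. Hence $S[C]=a(S'[C])\le Q$. ∎

**Lemma 2.3.** *For every forest $P$ there is an integer $N$ with the following property. If $(Q;A_1,\dots,A_r)$ is a marked pattern and $Q\le P$, then there is $J\subset\{1,\dots,r\}$ such that*
$$r-|J|\le N\qquad\text{and}\qquad Q\Big[\bigcup_{j\in J}A_j\Big]\le P .$$

*Proof.* Let $\mathcal C$ be the class of marked forests $(S;C)$ with $S[C]\not\le P$. By Lemma 2.1 for the alphabet $\Sigma\times\{0,1\}$, it has a finite basis $(S_1;C_1),\dots,(S_N;C_N)$.

Given $(Q;A_1,\dots,A_r)$, choose $J$ maximal such that $Q'=Q[\bigcup_{j\in J}A_j]\le P$. For each $j\notin J$ we have $(Q';A_j)\in\mathcal C$.

If there were more than $N$ such indices, two of them, say $i\ne j$, would satisfy
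$$(S_l;C_l)\le(Q';A_i),\qquad (S_l;C_l)\le(Q';A_j)$$
for the same $l$. Now $(Q';A_i,A_j)$ is a marked pattern, since it is obtained by a substitution. Lemma 2.2 gives $S_l[C_l]\le Q'\le P$, contrary to $(S_l;C_l)\in\mathcal C$. ∎

**Theorem 2.4 (Doubling).** *For every pattern $P$ there are $R\subset P$ and an integer $N$ such that every chain contains at most $N$ nodes of $R$, and*
$$P[P\setminus R]\le P .$$

*Proof.* For a marked forest $\mathbf Q=(Q;A_1,\dots,A_r)$, let $\mathbf Q^+$ be the forest over $\Sigma$ obtained by doubling all unmarked nodes. We prove the following claim by induction on $P$:

> There is a marked pattern $\mathbf Q=(Q;A_1,\dots,A_r)$ with $P\le Q$ and $\mathbf Q^+\le P$.

This is trivial for the empty pattern. If $\mathbf Q$ works for $P$, then $aQ$, with its root as an additional antichain, works for $aP$.

Let $P$ be the union of a countable directed family of patterns satisfying the claim. Choose a cofinal sequence $P_1\le P_2\le\cdots$ in the family, allowing repetitions. Let $\mathbf Q_n$ work for $P_n$, and let $N$ be given by Lemma 2.3 for $P$.

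The forest $\mathbf Q_n^+$, with its inherited marks, is a marked pattern, and $\mathbf Q_n^+\le P$. By Lemma 2.3, we can erase all but at most $N$ of the marks of $\mathbf Q_n$ and still have $\mathbf Q_n^+\le P$. After renumbering and adding empty antichains, all the $\mathbf Q_n$ are patterns over the same finite alphabet $\Sigma\times\{0,\dots,N\}$.

By Lemma 2.1, some subsequence $(\mathbf Q_{n_k})$ is increasing over this alphabet. Its disjoint union $\mathbf Q$ is a marked pattern. Cofinality gives $P\le Q$, and (F1) gives $\mathbf Q^+\le P$. This proves the claim.

Finally, take $\mathbf Q$ as in the claim and a morphism $h:P\to Q$. Put $R=h^{-1}(A_1\cup\dots\cup A_r)$. Since $h$ maps chains injectively to chains, every chain meets $R$ in at most $r$ nodes. Moreover, $h$ induces a morphism $P[P\setminus R]\to\mathbf Q^+$, and $\mathbf Q^+\le P$. ∎

## 3. The matching theorem

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. "For most $n$" means for all $n$ in some member of $\mathcal U$. For a finite set $u$ and $n>\max u$, write $u+n=u\cup\{n\}$, with $\max\emptyset=0$.

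A *front* is a family $\mathcal F$ of nonempty finite subsets of $\mathbb N$ such that every infinite subset of $\mathbb N$ has exactly one initial segment in $\mathcal F$. Let $T$ be the set of all initial segments of members of $\mathcal F$. It has no infinite chain under the initial segment order. If $u\in T\setminus\mathcal F$, then $u+n\in T$ for every $n>\max u$. We can therefore define objects on $T$ recursively, starting at $\mathcal F$ and working towards $\emptyset$.

A *rule* is a map $\Phi:T\times T\to\mathcal U$. A pair $(s,t)\in\mathcal F\times\mathcal F$ *obeys* $\Phi$ if
$$n\in\Phi\big(s\cap[1,n),\,t\cap[1,n)\big)\qquad\text{for every }n\in s\cup t .$$

**Theorem 3.1 (Matching).** *Let $\mathcal F$ be a front and $\Sigma$ a finite set. For each $s\in\mathcal F$, let a colouring $\chi_s:s\to\Sigma$ and a set $E_s\subset s$ be given. There is an integer $N$ such that every rule is obeyed by some pair $(s,t)$ satisfying*
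$$s\cap t\subset E_s,\qquad |E_s\setminus t|\le N,\qquad \chi_s=\chi_t\ \text{ on }s\cap t .$$
*If $\sup_s|E_s|<\infty$, one can take $N=0$.*

*Proof.* By refining the colours, assume that $E_s=\chi_s^{-1}(\Sigma_+)$ for a fixed set $\Sigma_+\subset\Sigma$.

**Step 1: predicting colours.** Since $\Sigma$ is finite, we can recursively define, for $u\in T\setminus\mathcal F$, a colouring $\chi_u:u\to\Sigma$ and a colour $c(u)$ such that, for most $n$,
$$\chi_{u+n}|_u=\chi_u,\qquad \chi_{u+n}(n)=c(u). \tag{3.1}$$

**Step 2: extracting a pattern.** Put $P_s=\emptyset$ for $s\in\mathcal F$. Let $u\in T\setminus\mathcal F$, and suppose the patterns $P_{u+n}$ have been defined. Let $G_u$ be the set of $n>\max u$ that satisfy (3.1) and
$$P_{u+n}\le P_{u+n'}\quad\text{for most }n'. \tag{3.2}$$
Then $G_u\in\mathcal U$. Indeed, if (3.2) failed for most $n$, we could choose $n_1<n_2<\cdots$ with $P_{u+n_i}\not\le P_{u+n_j}$ for all $i<j$, contrary to Lemma 2.1.

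By (3.2), the family $(P_{u+n})_{n\in G_u}$ is directed. Thus
$$P_u=c(u)\Big(\bigsqcup_{n\in G_u}P_{u+n}\Big)$$
is a pattern. By (F2) and (3.2), every tree $S$ satisfies
$$S\le\bigsqcup_{n\in G_u}P_{u+n}\quad\Longrightarrow\quad S\le P_{u+n}\text{ for most }n. \tag{3.3}$$

Call the step from $u$ to $u+n$ *allowed* if $n\in G_u$. We identify $P_u$ with the set of members of $T\setminus\mathcal F$ reachable from $u$ by zero or more allowed steps, labelled by $c$. If $s\in\mathcal F$ is reached by allowed steps, one of which goes from $u$ to $u+n$, then $\chi_s(n)=c(u)$ by (3.1).

**Step 3: constructing the pair.** Apply Theorem 2.4 to $P_\emptyset$, obtaining $R$ and $N$. For $u$ reachable from $\emptyset$, put $D_u=P_u[P_u\setminus R]$.

Given a rule $\Phi$, start with $u=v=\emptyset$. At each move we choose $n\in\Phi(u,v)$, larger than all integers chosen so far, and append it to $u$, to $v$, or to both. We use only allowed steps. These requirements hold for most $n$. We maintain the invariant
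$$D_u\le P_v ,$$
which holds initially by Theorem 2.4.

Suppose $u\notin\mathcal F$. Then $D_u\neq\emptyset$, so $v\notin\mathcal F$. There are three cases.

* **(a)** If $u\in R$ or $c(u)\notin\Sigma_+$, append $n$ to $u$ only. The invariant persists because $D_{u+n}\le D_u$.

* **(b)** If (a) does not apply and $c(v)\ne c(u)$, append $n$ to $v$ only. By (F3) and (3.3), $D_u\le P_{v+n}$ for most $n$, and we choose such an $n$.

* **(c)** Otherwise $u\notin R$ and $c(u)=c(v)=a\in\Sigma_+$. Then $D_u=aaD'$, where $D'=\bigsqcup_{m\in G_u}D_{u+m}$. By (F3) and (3.3), $aD'\le P_{v+n}$ for most $n$. Hence $D_{u+n}\le aD'\le P_{v+n}$ for most $n$. Append such an $n$ to both sets.

Since $T$ has no infinite chain, $u$ reaches some $s\in\mathcal F$ after finitely many moves. Then extend $v$ alone until it reaches some $t\in\mathcal F$.

The pair $(s,t)$ obeys $\Phi$. The elements of $s\cap t$ are exactly those chosen in case (c). They lie in $E_s$ and have the same colour in both sets. Every element of $E_s\setminus t$ was chosen in case (a) at a node $u\in R$. These nodes form a chain, so there are at most $N$ of them.

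**The bounded case.** Suppose $\sup_s|E_s|<\infty$. The word $W_s=(\chi_s(i))_{i\in E_s}$, read in increasing order, takes finitely many values. Define $W_u$ recursively as the value of $W_{u+n}$ for most $n$. Now allow the steps that satisfy (3.1) and $W_{u+n}=W_u$. Every reachable $s\in\mathcal F$ then has $W_s=W_\emptyset$.

Whenever $u$ or $v$ is outside $\mathcal F$ and has predicted colour outside $\Sigma_+$, extend that set alone. Elements with colours in $\Sigma_+$ will be appended only to both sets at once, so $u$ and $v$ have always read the same prefix of $W_\emptyset$. When neither set can be extended alone, either both lie in $\mathcal F$, or $c(u)=c(v)$ is the next letter of $W_\emptyset$. In the latter case append a common integer. Choosing all integers according to the rule, we end with $s\cap t=E_s$ and matching colours. ∎

## 4. Suppression up to boundedly many coordinates

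In this section $(x_n)$ is weakly null and $\|x_n\|\le1$. For $M\subset\mathbb N$, put
$$\mathcal Q(M)=\{a\in c_{00}:\operatorname{supp}a\subset M,\ \|a\|_\infty\le1\}.$$
Each property of $M$ obtained below passes to its infinite subsets.

Part (i) of the next proposition is the key estimate. Part (ii) is a version of known results on Schreier unconditionality (compare [DOSZ, CD]), and follows from the same proof.

**Proposition 4.1.** *Let $Y\subset X$ be nonempty and compact, and let $B,\eta>0$. Every infinite set of integers has an infinite subset $M$ for which there is an integer $N$ such that the following hold for all $y\in Y$, $a\in\mathcal Q(M)$, $f\in B_{X^*}$ and finite $E\subset M$.*

*(i) If*
$$\min\Big\{\sum_{i\in E}|f(x_i)|,\ \sum_{i\in E}|a_i|\Big\}\le B, \tag{4.1}$$
*then there is $R\subset E$ with $|R|\le N$ and*
$$|f(y+x_{E\setminus R}(a))|\le\|y+x(a)\|+\eta .$$

*(ii) If $|E|\le B$, then $\|y+x_E(a)\|\le\|y+x(a)\|+\eta$.*

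*Proof.* (i) By (4.1), the left side of the desired inequality is at most $B+\max_{y\in Y}\|y\|$. So only a bounded range of values of $\|y+x(a)\|$ matters. Take finite nets in this range and in $Y$, decrease $\eta$, and pass to subsets finitely many times. It then suffices to fix $y$ and $r\ge0$, and to obtain the bound $r+\eta$ under the assumption $\|y+x(a)\|\le r$. After relabelling, the given infinite set is $\mathbb N$.

Call a nonempty finite set $s$ *bad* if there are $a^s\in\mathcal Q(s)$, $f_s\in B_{X^*}$ and $E_s\subset s$ satisfying (4.1), such that $\|y+x(a^s)\|\le r$ and
$$|f_s(y+x_{E_s\setminus R}(a^s))|>r+\eta\qquad\text{whenever }|R|\le\min s . \tag{4.2}$$
If some infinite $M$ has no bad initial segment, then $M$ and $N=\min M$ work. Suppose there is no such $M$. The bad sets with no proper bad initial segment then form a front $\mathcal F$. Fix witnesses for each $s\in\mathcal F$.

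Choose $\rho>0$ with $(B+4)\rho<\eta$. Partition the unit ball of the scalar field into finitely many cells of diameter at most $\rho$. Colour $i\in s$ by the pair of cells containing $a^s_i$ and $f_s(x_i)$. Let $N_0$ be given by Theorem 3.1.

For $u\in T\setminus\mathcal F$, define recursively
$$f_u=w^*\text{-}\lim_{n\to\mathcal U}f_{u+n}\in B_{X^*}.$$
Given $u,v\in T$, put $p=|u\cup v|+1$. Let $\Phi(u,v)$ consist of the integers $n>\max(u\cup v\cup\{N_0\})$ such that, for each $w\in\{u,v\}$,
$$|f_w(x_n)|\le2^{-p}\rho, \tag{4.3}$$
and, if $w\notin\mathcal F$,
$$|(f_{w+n}-f_w)(y)|+\sum_{i\in u\cup v}|(f_{w+n}-f_w)(x_i)|\le2^{-p}\rho . \tag{4.4}$$
Weak nullness and the definition of $f_w$ show that $\Phi(u,v)\in\mathcal U$.

Take a pair $(s,t)$ from Theorem 3.1 obeying this rule. For $i\in t\setminus s$, (4.3) bounds $|f_{s\cap[1,i)}(x_i)|$, and (4.4) bounds all later changes in this functional. Summing, and arguing symmetrically, we get
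$$\sum_{i\in t\setminus s}|f_s(x_i)|\le2\rho,\qquad \sum_{i\in s\setminus t}|f_t(x_i)|\le2\rho .$$
By (4.4), both $f_s(y)$ and $f_t(y)$ lie within $\rho$ of $f_\emptyset(y)$.

We have $s\cap t=E_s\setminus R$ with $|R|\le N_0\le\min s$. So by (4.2), the scalar
$$z=f_s\big(y+x_{s\cap t}(a^s)\big)$$
satisfies $|z|>r+\eta$. On $s\cap t$ the colours agree, so there $|a_i^s-a_i^t|\le\rho$ and $|f_s(x_i)-f_t(x_i)|\le\rho$.

If $\sum_{i\in E_s}|f_s(x_i)|\le B$, it follows that
$$|f_s(y+x(a^t))-z|\le(B+2)\rho .$$
If instead $\sum_{i\in E_s}|a_i^s|\le B$, it follows that
$$|f_t(y+x(a^s))-z|\le(B+4)\rho .$$
Both $y+x(a^s)$ and $y+x(a^t)$ have norm at most $r$. In either case $|z|<r+\eta$, a contradiction.

(ii) Repeat the argument with $|E_s|\le B$ in place of (4.1), and with only $R=\emptyset$ in (4.2). The condition $|E_s|\le B$ implies (4.1), and the last assertion of Theorem 3.1 gives $N_0=0$. ∎

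**Corollary 4.2.** *Given $B,\eta>0$, every infinite set has an infinite subset $M$ such that*
$$|f(x_E(a))|\le2\|x(a)\|+\eta$$
*whenever $a\in\mathcal Q(M)$, $f\in B_{X^*}$ and a finite set $E\subset M$ satisfy (4.1).*

*Proof.* Apply Proposition 4.1(i) with $Y=\{0\}$ and error $\eta/2$, obtaining $N$. Then apply (ii), with error $\eta/2$, to sets of size at most $N$. Add the estimates for $E\setminus R$ and $R$. ∎

**Corollary 4.3.** *Let $Y\subset X$ be nonempty and compact, and let $\delta,H,\eta>0$. Every infinite set has an infinite subset $M$ for which there is $N$ such that*
$$\|y+x_E(a)\|\le\|y+x(a)\|+\max_{R\subset E,\ |R|\le N}\|x_R(a)\|+\eta$$
*whenever $y\in Y$, $a\in\mathcal Q(M)$, $\|x(a)\|\le H$ and $E\subset\{i:|a_i|\ge\delta\}$.*

*Proof.* Put $B_0=2(2H+1)/\delta$, and first apply Corollary 4.2 with $B=B_0+1$ and error $1$. We claim that
$$\sum_{i\in E}|f(x_i)|\le4B_0$$
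for all $a,E$ as in the statement and all $f\in B_{X^*}$.

Otherwise, since $|f(x_i)|\le1$, there is $E'\subset E$ such that the numbers $a_if(x_i)$, $i\in E'$, lie in one closed quadrant and
$$B_0<\sum_{i\in E'}|f(x_i)|\le B_0+1 .$$
Then $|f(x_{E'}(a))|>\delta B_0/2=2H+1$, contradicting Corollary 4.2.

Now apply Proposition 4.1(i) with $B=4B_0$, and use a functional norming $y+x_E(a)$. ∎

## 5. Proofs of Theorems A, B and C

A semi-normalized weakly null sequence has basic subsequences with basis constant arbitrarily close to $1$. After passing to such a subsequence and rescaling if necessary, we assume that $\|x_n\|\le1$, that the basis constant is at most $\min\{2,1+\varepsilon\}$, and that
$$\|a\|_\infty\le C\|x(a)\|\qquad(a\in c_{00}) \tag{5.1}$$
for some $C\ge1$. Throughout, $\eta\in(0,1)$ is sufficiently small.

We use the following diagonal construction twice. Choose infinite sets $M_0\supset M_1\supset\cdots$, with $m_{n+1}=\min M_n$ and $M_{n+1}\subset M_n\setminus\{m_{n+1}\}$. Put
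$$I_n=\{m_1,\dots,m_n\},\qquad M=\{m_1,m_2,\dots\}.$$
Then $M\setminus I_n\subset M_n$, and the choice of $M_n$ may depend on $I_n$.

### Proof of Theorem C

It suffices to treat the three parts separately.

**Part 1.** By Corollary 4.3 and then Proposition 4.1(ii), both with $Y=\{0\}$, choose $M_n$ so that
$$\|x_E(b)\|\le2\|x(b)\|+2\eta$$
whenever $b\in\mathcal Q(M_n)$, $\|x(b)\|\le n+(n+1)/\eta$ and $E\subset\{i:|b_i|\ge\delta\}$.

Let $a\in\mathcal Q(M)$ and $\emptyset\ne E\subset\{i:|a_i|\ge\delta\}$. By (5.1), $\|x(a)\|\ge\delta/C$. Put $n=\lfloor\eta\|x(a)\|\rfloor$, and let $b$ be the restriction of $a$ to $M\setminus I_n$. Then
$$\|x(b)\|\le\|x(a)\|+n\le n+(n+1)/\eta .$$
Consequently
$$\|x_E(a)\|\le n+2(\|x(a)\|+n)+2\eta\le(2+3\eta+2C\eta/\delta)\|x(a)\| .$$

**Part 2.** Take $M$ from Corollary 4.2 with $B=1/\delta$. By homogeneity assume $\|x_E(a)\|=1/C$. We may also assume $\|x(a)\|\le1/C$, since otherwise there is nothing to prove. Then $a\in\mathcal Q(M)$ and $\sum_{i\in E}|a_i|\le B$. Hence $(1-C\eta)\|x_E(a)\|\le2\|x(a)\|$.

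**Part 3.** There is $B$ with $\sum_i|f(x_i)|\le B$ for all $f\in B_{X^*}$. Take $M$ from Corollary 4.2. Normalizing so that $\|x(a)\|=1/C$, we obtain $\|x_E(a)\|\le(2+C\eta)\|x(a)\|$. ∎

### A refinement of Theorem B

By the Brunel–Sucheston theorem, we may also assume that $(x_n)$ generates a spreading model. That is, for every finite scalar word $b=(b_1,\dots,b_k)$, the limit
$$\sigma(b)=\lim_{\substack{n_1<\dots<n_k\\ n_1\to\infty}}\Big\|\sum_{j=1}^kb_jx_{n_j}\Big\|$$
exists. For fixed $k$, the convergence is uniform on $\|b\|_\infty\le1$.

Spreading models of weakly null sequences are $1$-suppression unconditional. In particular, $\sigma(b)\le4\sigma(b')$ if $|b_j|\le|b'_j|$ for all $j$. Put
$$\Gamma=\sup\{\sigma(b):\|b\|_\infty\le1\},\qquad
\Delta(a)=\begin{cases}0,&\Gamma=\infty,\\ \min\{\|x(a)\|,\ \Gamma\|a\|_\infty\},&\Gamma<\infty.\end{cases}$$
For a finite set $R$, let $a|_R$ denote the word $(a_i)_{i\in R}$, read in increasing order.

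**Proposition 5.1.** *For every $\varepsilon>0$ there is an infinite set $M$ such that*
$$\|x_A(a)\|\le(1+\varepsilon)\|x(a)\|+\Delta(a)$$
*whenever $a\in c_{00}$ is supported in $M$ and the finite set $A\subset M$ satisfies*
$$|a_j|\le2|a_i|\qquad(i\in A,\ j\notin A). \tag{5.2}$$

Greedy sets satisfy (5.2), and $\Delta(a)\le\|x(a)\|$. So **Proposition 5.1 implies Theorem B**. The case $\Gamma=\infty$ is essentially the result of [CD], and we include it for completeness.

*Proof.* **Step 1.** If $\Gamma<\infty$, we first find an infinite set $L$ such that
$$\sigma(a|_R)\le\Delta(a)+5\eta\qquad(a\in\mathcal Q(L),\ R\subset L\text{ finite}). \tag{5.3}$$

Let $V$ be a finite $(\eta/\Gamma)$-net in the unit ball of the scalars. Rounding the entries of a word to $V$ changes $\sigma$ by at most $\eta$. Divide the words over $V$ into finitely many classes according to $\lfloor\sigma(b)/\eta\rfloor$. By Higman's lemma, which is Lemma 2.1 for finite chains, each class has a finite basis for the subword order. Hence there is $k$ such that every word $b$ with $\|b\|_\infty\le1$ has a subword $b'$ of length at most $k$ with
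$$\sigma(b)\le\sigma(b')+3\eta .$$

By Proposition 4.1(ii) and the definition of $\sigma$, choose $L$ so that
$$\sigma(a|_F)\le\|x_F(a)\|+\eta\le\|x(a)\|+2\eta\qquad(a\in\mathcal Q(L),\ F\subset L,\ |F|\le k).$$
Thus $\sigma(a|_R)\le\|x(a)\|+5\eta$ for every finite $R\subset L$. Also $\sigma(a|_R)\le\Gamma\|a\|_\infty$, and (5.3) follows.

If $\Gamma=\infty$, put $L=\mathbb N$.

**Step 2.** Put $\delta_n=\eta/(n+1)$. We carry out the diagonal construction inside $L$ so that
$$\|x_{I_n\cup E}(a)\|\le\|x(a)\|+\Delta(a)+7\eta \tag{5.4}$$
whenever
$$a\in\mathcal Q(I_n\cup M_n),\qquad \|x(a)\|\le1,\qquad E\subset\{i\in M_n:|a_i|\ge\delta_n\}.$$
For such $a$, the vector $x_{I_n}(a)$ lies in the compact set $Y_n=\{x(b):b\in\mathcal Q(I_n)\}$. Also $\|x_{M_n}(a)\|\le3$, since the basis constant is at most $2$.

Suppose $\Gamma<\infty$. Apply Corollary 4.3 with $Y_n$, $\delta_n$ and $H=3$, obtaining $M_n$ and $N_n$. Delete finitely many elements of $M_n$ so that $\|x_R(a)\|\le\sigma(a|_R)+\eta$ whenever $R\subset M_n$, $|R|\le N_n$ and $\|a\|_\infty\le1$. Together with (5.3), this gives (5.4).

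Suppose $\Gamma=\infty$. By unconditionality of $\sigma$, there is $k$ such that $\sigma(b)>5$ for every word of length $k$ whose entries have modulus at least $\delta_n$. Choose $M_n$ by Proposition 4.1(ii) with $Y_n$ and $B=k$. Delete finitely many elements so that $\|x_F(a)\|>4$ whenever $F\subset M_n$, $|F|=k$ and $\delta_n\le|a_i|\le1$ on $F$.

For $a$ as in (5.4), Proposition 4.1(ii) with $y=0$ gives $\|x_F(a)\|\le3+\eta$ for all $F\subset M_n$ with $|F|\le k$. Hence $|E|<k$. Proposition 4.1(ii) with $y=x_{I_n}(a)$ now gives (5.4).

**Step 3.** Let $a\ne0$ and $A$ be as in the statement. Normalize so that $\|x(a)\|=1/C$. Then $a\in\mathcal Q(M)$. We may assume that $A\ne\emptyset$ and $\tau=\min_{i\in A}|a_i|>0$, since otherwise $x_A(a)$ is $0$ or $x(a)$.

Put $n=\lfloor\eta/\tau\rfloor$. Then $\tau>\delta_n$, so (5.4) applies to $E=A\setminus I_n$. By (5.2),
$$\|x_{I_n\cup E}(a)-x_A(a)\|\le\sum_{j\in I_n\setminus A}|a_j|\le2n\tau\le2\eta .$$
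Therefore $\|x_A(a)\|\le(1+9C\eta)\|x(a)\|+\Delta(a)$. ∎

### Proof of Theorem A

If $X$ contains $c_0$ or $\ell_1$, James's distortion theorem gives a normalized sequence that is $(1+\varepsilon)$-equivalent to the corresponding unit vector basis. It is $(1+\varepsilon)$-quasi-greedy.

Otherwise, by Rosenthal's $\ell_1$ theorem (Dor's version for complex scalars), $X$ contains a normalized weakly null sequence. Pass to a subsequence as above, and take $M$ from Proposition 5.1 with $\varepsilon/2$. If $\Gamma=\infty$, we are done.

Suppose $\Gamma<\infty$, and fix $H\ge\max\{1,8\Gamma/\varepsilon\}$. The norms $\|\sum_{i\in F}x_i\|$, over finite $F\subset M$, are unbounded. Otherwise $(x_i)_{i\in M}$ would be equivalent to the unit vector basis of $c_0$. We can therefore choose finite sets $F_1<F_2<\cdots$ in $M$ with
$$h_n=\Big\|\sum_{i\in F_n}x_i\Big\|\in[H,H+1].$$
The sequence $u_n=h_n^{-1}\sum_{i\in F_n}x_i$ is normalized and has basis constant at most $2$.

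Let $z=\sum b_nu_n=x(a)$ be a finite linear combination. Then
$$\|a\|_\infty\le\|b\|_\infty/H\le4\|z\|/H .$$
If $G$ is greedy for $b$, then $A=\bigcup_{n\in G}F_n$ satisfies (5.2), because $h_m/h_n\le2$ for all $m,n$. Hence
$$\Big\|\sum_{n\in G}b_nu_n\Big\|\le\Big(1+\frac\varepsilon2+\frac{4\Gamma}{H}\Big)\|z\|\le(1+\varepsilon)\|z\| .\qquad∎$$

## 6. The constant 2 is optimal

Theorem D follows from Theorem C and the next proposition, on letting $k\to\infty$.

**Proposition 6.1.** *For every integer $k\ge2$ there is an equivalent norm on $c_0$, with $\|e_n\|=1$ for all $n$, that has the following property. Every infinite subset of $\mathbb N$ supports a vector $z\in c_{00}$ with*
$$\|z\|_\infty=1,\qquad\|z\|\le1+\frac{12}k,\qquad\Big\|\sum_{|z_i|\ge k^{-k}}z_ie_i\Big\|\ge2 .$$

The construction combines Maurey–Rosenthal coding [MR], Rademacher-type colour patterns as in [DOSZ], and repeated averages [AMT].

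Recall the Schreier families. The family $\mathcal S_0$ consists of the sets with at most one element. A nonempty set belongs to $\mathcal S_{n+1}$ if it is a union of nonempty sets $G_1<\dots<G_d$ from $\mathcal S_n$ with $d\le\min G_1$. Each family contains $\emptyset$, and $\mathcal S_n\subset\mathcal S_{n+1}$. For a probability measure $\mu$ on $\mathbb N$, put
$$|\mu|_n=\sup_{G\in\mathcal S_n}\mu(G).$$
The following facts are standard.

**Lemma 6.2.** *Let $n\ge1$.*

*(a) Let $\mu_j$ be probability measures on finite sets $F_1<\dots<F_d$, with $|\mu_j|_{n-1}\le(d\max F_{j-1})^{-1}$ for $j\ge2$. Then $\sum_j\mu_j(G)\le2$ for every $G\in\mathcal S_n$.*

*(b) For every $\eta>0$, every infinite set contains some $F\in\mathcal S_n$ carrying a probability measure $\mu$ with $|\mu|_{n-1}\le\eta$.*

*Proof.* (a) Let $F_{j_0}$ be the first of the sets that meets $G$, if there is one. Then $G$ is a union of at most $\max F_{j_0}$ members of $\mathcal S_{n-1}$. So $\mu_j(G)\le1/d$ for every $j>j_0$.

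(b) For $n=1$, use a uniform measure. To pass from $n$ to $n+1$, take $d\ge2/\eta$ and average $d$ measures as in (a), with $F_j\in\mathcal S_n$ and $\min F_1\ge d$. ∎

*Proof of Proposition 6.1.* Put $\theta=1/k$. A *configuration* $\gamma$ consists of nonempty finite sets
$$F_0<\{m\}<F_1<\dots<F_N,\qquad N=k^{2^m}\le\min F_1,$$
and probability measures $\mu_j$ on $F_j$, subject to the conditions below.

The *code* of $\gamma$ is $\ell=\sum_{i\in F_0}2^{i-1}<2^m$. Define *levels* by
$$w(0)=k+1,\qquad w(j)=1+\big(\lfloor(j-1)/k^\ell\rfloor\bmod k\big)\quad(1\le j\le N).$$
Thus $w(1),\dots,w(N)$ cycles through $1,\dots,k$ in runs of length $k^\ell$. We require
$$F_j\in\mathcal S_{2w(j)},\qquad|\mu_j|_{2w(j)-1}\le\theta^{k+2}\qquad(0\le j\le N),$$
and
$$|\mu_j|_{2w(j)-1}\le(N\max F_{j-1})^{-1}\qquad(2\le j\le N).$$
By Lemma 6.2(b), every infinite set contains a configuration.

Regarding measures as functionals, define
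$$z_\gamma=-\theta^{k+1}\mathbf 1_{F_0}+e_m+\sum_{j=1}^N\theta^{w(j)}\mathbf 1_{F_j},$$
$$f_\gamma=\theta^{-k-1}\mu_0+e_m^*+\frac1N\sum_{j=1}^N\theta^{-w(j)}\mu_j,$$
and
$$\|z\|=\max\Big\{\|z\|_\infty,\ \sup_\gamma|f_\gamma(z)|\Big\}.$$
The coordinates of $f_\gamma$ lie in $[0,1]$, and their sum is at most $1+2k^{k+1}$. So this is an equivalent norm on $c_0$, and $\|e_n\|=1$.

Thresholding $z_\gamma$ at $\theta^k$ removes exactly $F_0$, and $f_\gamma$ takes the value $2$ on the resulting vector. It remains to prove that
$$|f_\gamma(z_{\gamma'})|\le1+12\theta \tag{6.1}$$
for all configurations $\gamma,\gamma'$. We use primes for the data of $\gamma'$.

**Only equal levels interact.** Fix $j\in\{0,\dots,N\}$ and put $c=w(j)$. The set where $|z_{\gamma'}|>\theta^c$ consists of $m'$ and at most $N'$ successive members of $\mathcal S_{2c-2}$, all contained in $[N',\infty)$. It is therefore a union of two members of $\mathcal S_{2c-1}$. So it contributes at most $2\theta^{k+2-c}\le2\theta$ in modulus to $\theta^{-c}\mu_j(z_{\gamma'})$. The set where $|z_{\gamma'}|<\theta^c$ contributes at most $\theta$.

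For $1\le j\le N$ and $1\le i\le N'$, let $b_{ji}=\mu_j(F_i')$ if $w(j)=w'(i)$, and $b_{ji}=0$ otherwise. Put
$$\alpha=\mu_0(F_0')\in[0,1],\qquad\beta=\frac1N\sum_{j,i}b_{ji}\in[0,1].$$
The preceding estimates give
$$\big|f_\gamma(z_{\gamma'})-\big(-\alpha+z_{\gamma'}(m)+\beta\big)\big|\le6\theta . \tag{6.2}$$

If $m\ne m'$, then $|z_{\gamma'}(m)|\le\theta$, and (6.1) follows. If $m=m'$ and $F_0=F_0'$, then $\alpha=z_{\gamma'}(m)=1$, and (6.1) follows again.

**The remaining case.** Suppose $m=m'$ and $F_0\ne F_0'$. Then $N=N'$ and $\ell\ne\ell'$. By (6.2), it suffices to show that $\beta\le6\theta$.

The matrix $(b_{ji})$ has the following properties.

* Its row and column sums are at most $2$. For column $i$, apply Lemma 6.2(a) to $F_i'$ and the measures $\mu_j$ with $w(j)=w'(i)$.
* Its support is monotone: there are no nonzero entries $b_{j_1i_1},b_{j_2i_2}$ with $j_1<j_2$ and $i_1>i_2$.
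* Its entry $b_{ji}$ vanishes unless $w(j)=w'(i)$.

These properties are symmetric under transposition, so we may assume $\ell>\ell'$.

For each of the $N/k^\ell$ runs $I$ of $w$, let $J_I$ be the smallest interval, possibly empty, containing all columns with a nonzero entry in a row of $I$. By monotonicity, these intervals become disjoint after their last points are removed. Hence $\sum_I|J_I|\le2N$.

In any interval $J$, the function $w'$ takes a prescribed value at most $|J|/k+k^{\ell'}$ times. Therefore
$$\sum_{j,i}b_{ji}\le2\sum_I\Big(\frac{|J_I|}k+k^{\ell'}\Big)\le\frac{4N}k+2Nk^{\ell'-\ell}\le\frac{6N}k .$$
Thus $\beta\le6\theta$, which proves (6.1). ∎
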